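\documentclass[a4paper,10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}

\newcommand{\NP}{\mathrm{NP}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\CU}{\mathcal{U}}
\DeclareMathOperator{\ride}{ride}
\DeclareMathOperator{\prt}{part}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\err}{err}

\begin{document}

\title{Approximating the Shortest Dial-a-Ride Tour and the\\ Cheapest Edge Partition of a Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the non-preemptive \textsc{Dial-a-Ride} problem, a vehicle of capacity $k$ must carry objects between the $N$ points of a metric space along a shortest tour, and an object may leave the vehicle only at its destination. In the \textsc{Edge Partition} problem, the edges of a graph must be split into parts of size at most $k$ so that the numbers of vertices of the parts have minimum sum.
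The known approximation ratios for both problems are polynomial, yet no superconstant lower bound seems to have been proved for either of them.
We show that both problems are NP-hard to approximate within any constant factor. We also show that, for some constant $c$, neither has a polynomial-time $N^{1/(\log\log N)^c}$-approximation unless the Exponential Time Hypothesis fails, and that neither has a polynomial-time $N^{o(1)}$-approximation unless the gap version of that hypothesis fails.
The results hold for \textsc{Edge Partition} on simple bipartite graphs, and for \textsc{Dial-a-Ride} even when all distances between distinct points are equal.
\end{abstract}

\section{Introduction}

Let $(P,\mathrm{dist})$ be a metric space with $N$ points, one of which is the \emph{depot}. An \emph{object} has a source and a destination in $P$. A \emph{tour} is a sequence of points that begins and ends at the depot, together with, for each object, a visit to its source at which it is loaded and a later visit to its destination at which it is unloaded. The object is \emph{on board} between these two visits. The tour has \emph{capacity} $k$ if at most $k$ objects are on board during each move, and its \emph{length} is the total distance travelled. A metric is \emph{uniform} if any two distinct points are at distance $1$.

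A \emph{$k$-edge partition} of a graph is a partition of its edge set into parts with at most $k$ edges each. The cost of a part is the number of vertices incident with its edges, and the cost of the partition is the sum of the costs of its parts.

We study the minimization versions of the following two problems.

\medskip
\noindent\fbox{\parbox{.95\textwidth}{
\textsc{Dial-a-Ride}\\
\textbf{Instance}: A metric space with a depot; a set of objects; positive integers $k$ and $b$.\\
\textbf{Question}: Is there a tour of capacity $k$ and length at most $b$?
}}

\medskip
\noindent\fbox{\parbox{.95\textwidth}{
\textsc{Edge Partition}\\
\textbf{Instance}: A graph $G$ on $N$ vertices; positive integers $k$ and $b$.\\
\textbf{Question}: Does $G$ have a $k$-edge partition of cost at most $b$?
}}
\medskip

\textsc{Dial-a-Ride} is one of the basic models of vehicle routing. For $k=1$ it is the stacker crane problem, for which Frederickson, Hecht, and Kim~\cite{FHK} gave a $9/5$-approximation. In 1998, Charikar and Raghavachari~\cite{CR} gave the first nontrivial algorithm for arbitrary capacity. With the tree embeddings of~\cite{FRT}, its ratio is $O(\sqrt{k}\log N)$. Later, Gupta, Hajiaghayi, Nagarajan, and Ravi~\cite{GHNR} obtained the ratio $O(\sqrt{N}\log^2 N)$ by reducing the problem to $k$-\textsc{Forest}, a relative of \textsc{Densest $k$-Subgraph}.

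Much less is known about lower bounds. \textsc{Dial-a-Ride} contains the metric traveling salesman problem, so it is APX-hard, but as far as we know the existence of a constant-factor approximation has remained open. In the \emph{preemptive} variant, objects may wait at intermediate points. For that variant, G{\o}rtz~\cite{Gortz} proved a lower bound of $\Omega(\log^{1/4-\varepsilon}N)$, assuming that NP has no randomized quasi-polynomial-time algorithms. However, the preemptive variant has an $O(\log N)$-approximation in general and a constant-factor approximation on trees~\cite{CR,FRT}, so it cannot explain the polynomial ratios above.

\textsc{Edge Partition} comes from traffic grooming in optical rings, where a part is a set of demands that share a wavelength and its cost counts the multiplexers they need. Goldschmidt, Hochbaum, Levin, and Olinick~\cite{GHLO} proved that the problem is NP-hard and gave an $O(\sqrt{k})$-approximation. Amini, P\'erennes, and Sau~\cite{APS} ruled out approximation schemes for related grooming problems.

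A cheap part is a dense subgraph, so it is natural to compare both problems with \textsc{Densest $k$-Subgraph}. Manurangsi~\cite{Man} proved that the latter is hard to approximate within an almost polynomial factor under the Exponential Time Hypothesis (ETH). This does not transfer directly. A yes-instance of \textsc{Densest $k$-Subgraph} has \emph{one} dense subgraph, whereas a cheap edge partition must place \emph{almost every} edge in a dense subgraph. Feige and Kilian~\cite{FK} met a similar obstacle in passing from the independence number to the chromatic number, and overcame it by randomizing the witness in a zero-knowledge fashion.

\subsection{Our contributions}

We settle the question of constant-factor approximability for both problems. We begin with two lemmas that allow us to treat \textsc{Edge Partition} on bipartite graphs and \textsc{Dial-a-Ride} on uniform metrics together. Using them, we prove that both problems are NP-hard to approximate within any constant factor (Theorem~\ref{thm:np}). The reduction is deterministic and starts from vertex cover in hypergraphs, whose hardness is due to Dinur, Guruswami, Khot, and Regev~\cite{DGKR}.

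Under stronger hypotheses we obtain much larger factors. We exclude the ratio $N^{1/(\log\log N)^c}$ under ETH and every ratio $N^{o(1)}$ under Gap-ETH (Theorem~\ref{thm:eth}). Here we follow the idea of Feige and Kilian. We re-encode a formula so that a random satisfying assignment, restricted to a sufficiently spread-out set of variables, has a distribution that can be computed without solving the formula. This lets us select a subgraph of Manurangsi's graph in which, for a satisfiable formula, dense subgraphs cover all edges almost evenly.

A uniform metric is the metric on the leaves of a star. Hence our lower bounds for \textsc{Dial-a-Ride} also hold on trees.

\section{Intractability results}

All graphs below are simple and have at least one edge. Logarithms are to base $2$, and $[t]=\{1,\dots,t\}$. We first relate tours to edge partitions.

\begin{definition}
Let $G$ be a bipartite graph with sides $L$ and $R$, and let $k$ be a positive integer. The \textsc{Dial-a-Ride} instance of $(G,k)$ is constructed as follows:
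\begin{enumerate}
\item[(i)] the points are the vertices of $G$ and a new depot, with the uniform metric;
\item[(ii)] each edge $\{x,y\}$ with $x\in L$ and $y\in R$ is an object with source $x$ and destination $y$;
\item[(iii)] the capacity is $k$.
\end{enumerate}
We write $\ride(G,k)$ for the minimum length of a tour in this instance, and $\prt(G,k)$ for the minimum cost of a $k$-edge partition of $G$.
\end{definition}

\begin{lemma}\label{lem:tour}
It holds that $\ride(G,k)\le 2\prt(G,k)$.
\end{lemma}

\begin{proof}
Serve the parts of an optimal partition one after another. For each part, visit its vertices in $L$ to load its objects, and then its vertices in $R$ to unload them. The resulting tour has capacity $k$ and length at most $\prt(G,k)+1$.
\end{proof}

Suppose that one of the two problems has an $\alpha$-approximation algorithm. Let $A(G,k)$ be the length of the tour that it returns, or twice the cost of the partition that it returns. In either case, Lemma~\ref{lem:tour} gives
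\begin{equation}\label{eq:sandwich}
\ride(G,k)\ \le\ A(G,k)\ \le\ 2\alpha\prt(G,k).
\end{equation}
It therefore suffices to bound $\prt$ from above and $\ride$ from below. For the lower bounds we use the following lemma.

\begin{lemma}\label{lem:windows}
For every positive integer $T$, there are sets $X_1,\dots,X_J\subseteq V(G)$ such that:
\begin{itemize}
\item $|X_j|\le T$ for every $j$, and $\sum_j |X_j|\le \ride(G,k)$; and
\item all but at most $k\cdot\ride(G,k)/T$ edges have both endpoints in a common $X_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Take an optimal tour in which consecutive points are distinct. Apart from its first and last points, it makes $\ride(G,k)-1$ visits. Cut these visits into consecutive blocks of size $T$, the last one possibly smaller, and let $X_j$ be the set of vertices of $G$ visited in block $j$. There are at most $\ride(G,k)/T$ moves from one block to the next. An object that is not loaded and unloaded within one block is on board during such a move, and each move carries at most $k$ objects.
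\end{proof}

\subsection{Inapproximability within constant factors}

A \emph{vertex cover} of a hypergraph $H$ is a set of vertices that meets every hyperedge. Let $\tau(H)$ denote the minimum size of a vertex cover.

\begin{theorem}[\cite{DGKR}]\label{thm:dgkr}
For every integer $D\ge 3$ and every $\varepsilon>0$, it is NP-hard to approximate $\tau(H)$ within a factor $D-1-\varepsilon$ on $D$-uniform hypergraphs.
\end{theorem}

We give a reduction that preserves $\tau(H)$ up to a factor $O(\sqrt D)$. Fix $D\ge 3$, and let $H$ be a $D$-uniform hypergraph with $n$ vertices and at least one hyperedge. Set
\[
B=2^{D+5}n,\qquad I=V(H)\times[B],\qquad s=|I|=nB,\qquad
\beta=\frac{1}{16Ds},\qquad \mu=\frac{\beta^2}{s^2}.
\]
A \emph{copy} of a hyperedge $e$ is a set of the form $\{(v,b_v): v\in e\}\subseteq I$. Thus each hyperedge has $B^D$ copies. Let $\CU$ be the set of all copies of all hyperedges, and let $q$ be the least prime with
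\begin{equation}\label{eq:q}
q\ \ge\ 2^{D+4}\,|\CU|\,s/\mu .
\end{equation}
Since $q\ge s$, we may identify $I$ with a subset of the field $\F_q$. Let $\Omega$ be the set of univariate polynomials over $\F_q$ of degree less than $2D$, and let $M=|\Omega|=q^{2D}$. By interpolation, if $x$ is uniform in $\Omega$, then any $2D$ of the values $x(i)$, $i\in I$, are independent and uniform in $\F_q$. For $u\subseteq I$, we write $x|_u=(x(i))_{i\in u}$.

\begin{definition}
The bipartite graph $G_H$ and the capacity $k_H$ are constructed as follows:
\begin{enumerate}
\item[(i)] the sides $L$ and $R$ are disjoint copies of $\Omega$;
\item[(ii)] for $u\in\CU$, the set $E_u$ consists of the pairs $(x,y)\in L\times R$ with $x|_u=y|_u$, so it has $K=M^2/q^D$ elements;
\item[(iii)] the edge set is $\bigcup_{u\in\CU}E_u$, and $k_H=|\CU|K/q$.
\end{enumerate}
\end{definition}

For fixed $D$, this construction takes polynomial time. A vertex cover of $H$ yields a cheap partition.

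\begin{lemma}\label{lem:np-upper}
It holds that $\prt(G_H,k_H)\le 2MB\,\tau(H)$.
\end{lemma}

\begin{proof}
Let $C$ be a minimum vertex cover. We use one part for each pair $(i,a)$ with $i\in C\times[B]$ and $a\in\F_q$. Given an edge $(x,y)$, choose $u$ with $(x,y)\in E_u$, choose $i\in u\cap(C\times[B])$, and put the edge in part $(i,x(i))$.

Each $u$ containing $i$ contributes at most $K/q$ edges to part $(i,a)$, so this part has at most $k_H$ edges. All of their endpoints take the value $a$ at $i$, so the part costs at most $2M/q$. There are $|C|Bq$ parts.
\end{proof}

For the converse, let $\lambda=\ride(G_H,k_H)/M$. In Lemmas~\ref{lem:many} and~\ref{lem:few} we assume that $\lambda\le s$. Apply Lemma~\ref{lem:windows} with $T=\lfloor\mu M\rfloor\ge \mu M/2$. Call an edge \emph{missed} if no $X_j$ contains both of its endpoints. By~\eqref{eq:q}, the number of missed edges is at most
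\begin{equation}\label{eq:missed}
\frac{|\CU|K}{q}\cdot\frac{2s}{\mu}\ \le\ 2^{-D-3}K .
\end{equation}
Let $f_j:\Omega\to\{0,1\}$ be the indicator function of the polynomials that occur in $X_j$, on either side. Let $\mu_j=\Ex[f_j(x)]$, where $x$ is uniform in $\Omega$. Then
\[
\mu_j\le\mu\qquad\text{and}\qquad \sum_j\mu_j\le\lambda .
\]
For $i\in I$, $a\in\F_q$, $u\in\CU$, and $z\in\F_q^{\,u}$, define
\[
g_{j,i}(a)=\Ex[f_j(x)\mid x(i)=a],\qquad
g_{j,u}(z)=\Ex[f_j(x)\mid x|_u=z].
\]

\begin{definition}
The \emph{weight} of a pair $(i,a)\in I\times\F_q$ is $w(i,a)=\sum_j g_{j,i}(a)^2$. The pair is \emph{heavy} if $w(i,a)\ge 1/(8D)$.
\end{definition}

We bound the number of heavy pairs in both directions. The lower bound comes from a vertex cover that they induce.

\begin{lemma}\label{lem:many}
There are at least $\tau(H)Bq/2$ heavy pairs.
\end{lemma}

\begin{proof}
Fix a hyperedge $e$. Choose a copy $u$ of $e$ and a vector $z\in\F_q^{\,u}$ uniformly at random. We show that, with probability greater than $1-2^{-D}$, one of the pairs $(i,z_i)$, $i\in u$, is heavy.

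Exactly $K/q^D$ edges $(x,y)$ satisfy $x|_u=y|_u=z$, and at most a fraction $g_{j,u}(z)^2$ of them have both endpoints in $X_j$. Thus, if $\sum_j g_{j,u}(z)^2<1/2$, then more than half of these edges are missed. For a fixed $u$, distinct vectors $z$ give disjoint sets of edges. Hence~\eqref{eq:missed} implies
\begin{equation}\label{eq:covered}
\Pr\Big[\sum_j g_{j,u}(z)^2<1/2\Big]\ \le\ 2^{-D-2}.
\end{equation}

Next, we compare $g_{j,u}$ with the functions $g_{j,i}$. Let $\omega$ be a primitive complex $q$-th root of unity. For each $\gamma\in\F_q^{\,I}$ with at most $D$ nonzero coordinates, let
\[
\chi_\gamma(x)=\omega^{\sum_i\gamma_i x(i)}\qquad\text{and}\qquad
\hat f_j(\gamma)=\Ex\big[f_j(x)\overline{\chi_\gamma(x)}\big].
\]
These characters are orthonormal by $2D$-wise independence. Bessel's inequality therefore gives $\sum_\gamma|\hat f_j(\gamma)|^2\le\mu_j$. The conditional expectation of $f_j$ given $x|_u$ is its orthogonal projection onto the span of the $\chi_\gamma$ with $\gamma$ supported in $u$. Separating the supports of size $0$, size $1$, and size at least $2$, we obtain
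\begin{equation}\label{eq:split}
g_{j,u}(z)=\mu_j+\sum_{i\in u}\big(g_{j,i}(z_i)-\mu_j\big)+h_{j,u}(z).
\end{equation}
Here $h_{j,u}$ is real, and $\Ex_z[h_{j,u}(z)^2]$ is the sum of $|\hat f_j(\gamma)|^2$ over all $\gamma$ whose support lies in $u$ and has at least two elements. A fixed set with at least two elements lies in a random copy of $e$ with probability at most $1/B^2$. Consequently, $\Ex_{u,z}[h_{j,u}(z)^2]\le\mu_j/B^2$.

By~\eqref{eq:split}, we have $0\le g_{j,u}(z)\le\sum_{i\in u}g_{j,i}(z_i)+h_{j,u}(z)$. Squaring and summing over $j$ yields
\begin{equation}\label{eq:compare}
\sum_j g_{j,u}(z)^2\ \le\ 2\sum_{i\in u}w(i,z_i)+2\err(u,z),
\end{equation}
where
\[
\err(u,z)=\sum_j\Big(h_{j,u}(z)^2+\sum_{i\in u}\ \sum_{i'\in u\setminus\{i\}}g_{j,i}(z_i)\,g_{j,i'}(z_{i'})\Big)\ \ge\ 0 .
\]
The coordinates of $z$ are independent, and each $g_{j,i}$ has mean $\mu_j$. Therefore
\[
\Ex[\err(u,z)]\ \le\ \sum_j\Big(\frac{\mu_j}{B^2}+D^2\mu_j^2\Big)
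\ \le\ \frac{s}{B^2}+D^2\mu s
\ =\ 2^{-D-5}+\frac{1}{256s^3}\ \le\ 2^{-D-4}.
\]
By Markov's inequality, $\err(u,z)>1/8$ has probability at most $2^{-D-1}$. Together with~\eqref{eq:covered} and~\eqref{eq:compare}, this shows that $\sum_{i\in u}w(i,z_i)\ge 1/8$ except with probability at most $3\cdot 2^{-D-2}<2^{-D}$. Whenever this inequality holds, some pair $(i,z_i)$ is heavy.

For $v\in V(H)$, let $\rho_v$ be the fraction of heavy pairs among the $Bq$ pairs $((v,b),a)$. The $D$ pairs sampled above are independent, so $\prod_{v\in e}(1-\rho_v)<2^{-D}$. Hence some $v\in e$ has $\rho_v>1/2$. Since $e$ was arbitrary, $\{v:\rho_v>1/2\}$ is a vertex cover, and the lemma follows.
\end{proof}

For the upper bound, we use that each $X_j$ is too small to be dense in many overlapping sets of the form $\{x: x(i)=a\}$.

\begin{lemma}\label{lem:few}
There are at most $9\sqrt{D}\,q\lambda$ heavy pairs.
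\end{lemma}

\begin{proof}
For each pair $(i,a)$, define
\[
w_1(i,a)=\sum_{j\,:\,g_{j,i}(a)>\beta}g_{j,i}(a),\qquad
w_2(i,a)=\sum_{j\,:\,g_{j,i}(a)\le\beta}g_{j,i}(a)^2 .
\]
Then $w\le w_1^2+w_2$. So a heavy pair satisfies $w_1\ge 1/(4\sqrt D)$ or $w_2\ge 1/(16D)$.

Since $\sum_a g_{j,i}(a)=q\mu_j$, we have $\sum_{i,a}w_2(i,a)\le\beta sq\lambda=q\lambda/(16D)$. Thus at most $q\lambda$ pairs satisfy the second inequality.

To handle the first one, fix $j$, and let $Z(x)$ be the number of $i\in I$ with $g_{j,i}(x(i))>\beta$. Each of these $s$ events has probability at most $\mu_j/\beta$ by Markov's inequality, and they are pairwise independent. As $Z\le 1+\binom Z2$, we get
\[
\frac1q\sum_{(i,a)\,:\,g_{j,i}(a)>\beta}g_{j,i}(a)
\ =\ \Ex[f_j(x)Z(x)]
\ \le\ \mu_j+\frac{s^2\mu_j^2}{\beta^2}\ \le\ 2\mu_j .
\]
Summing over $j$ gives $\sum_{i,a}w_1(i,a)\le 2q\lambda$. Hence at most $8\sqrt D\,q\lambda$ pairs satisfy the first inequality.
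\end{proof}

\begin{theorem}\label{thm:np}
For every constant $\alpha\ge1$, it is NP-hard to approximate \textsc{Dial-a-Ride} within a factor $\alpha$, even on uniform metrics. The same holds for \textsc{Edge Partition}, even on bipartite graphs.
\end{theorem}

\begin{proof}
Choose $D$ so that $72\alpha\sqrt D<D-2$, and let $H$ be a $D$-uniform hypergraph. We have $\lambda\ge\tau(H)B/(18\sqrt D)$. Indeed, this follows from Lemmas~\ref{lem:many} and~\ref{lem:few} if $\lambda\le s$, and it is immediate if $\lambda>s=nB$. By~\eqref{eq:sandwich} and Lemma~\ref{lem:np-upper}, an $\alpha$-approximation for either problem gives
\[
\tau(H)\ \le\ \frac{18\sqrt D}{MB}\,A(G_H,k_H)\ \le\ 72\alpha\sqrt D\,\tau(H).
\]
This approximates $\tau(H)$ within a factor smaller than $D-2$, which is NP-hard by Theorem~\ref{thm:dgkr}.
\end{proof}

\subsection{On formulas with locally simulatable solutions}

We now prepare the reduction for the larger factors. For a $3$-CNF formula $\phi$, let $\val(\phi)$ be the largest fraction of its clauses that one assignment satisfies. We say that $\phi$ is \emph{$d$-bounded} if each variable occurs in at least one and at most $d$ clauses. Throughout this subsection, $d$ is a constant and $\phi$ is $d$-bounded. By repeating literals, we assume that each clause of $\phi$ has exactly three.

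Our encoding splits each value into additive shares and refreshes the shares after every operation, as in the private circuits of Ishai, Sahai, and Wagner~\cite{ISW}. We identify the additive group of the field $\F_8$ with $\F_2^3$. A clause is then satisfied exactly when the vector of its three literal values is invertible in $\F_8$.

\begin{definition}\label{def:psi}
The formula $\psi(\phi)$ is constructed as follows:
\begin{enumerate}
\item[(i)] For each variable $x$ of $\phi$, create five bits $x_1,\dots,x_5$, called its \emph{shares}.
\item[(ii)] For each clause $C$ and each $i\in[5]$, let $z_{0,i}\in\F_8$ denote the vector of the $i$-th shares of the three variables of $C$. For $i=1$, the coordinates of the negative literals are complemented.
\item[(iii)] For each clause $C$, create unknowns $r_j,e_{j,i},z_{j,i}\in\F_8$ for $i,j\in[5]$, each written with three new bits, and impose the \emph{constraints}
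\begin{align*}
z_{j,i}&=r_jz_{j-1,i}+e_{j,i} && (i,j\in[5]), \tag{a}\\
e_{j,1}+\dots+e_{j,5}&=0 && (j\in[5]), \tag{b}\\
z_{5,1}+\dots+z_{5,5}&=1. \tag{c}
\end{align*}
\item[(iv)] For each constraint, write one clause for each assignment to its bits that violates it. Split these clauses into clauses of size three in the usual way, using fresh auxiliary variables.
\end{enumerate}
\end{definition}

We call $j$ the \emph{step} of a constraint of type (a) or (b), and $i$ the \emph{row} of a constraint of type~(a). Whenever the bits of a constraint satisfy it, we fix values of its auxiliary variables that satisfy its clauses and depend only on those bits.

\begin{lemma}\label{lem:gap}
If $\phi$ has $m_0$ clauses, then $\psi(\phi)$ is $O(d)$-bounded and has $\Theta(m_0)$ variables and clauses. If $\val(\phi)\le1-\varepsilon$, then $\val(\psi(\phi))\le 1-\Omega(\varepsilon)$.
\end{lemma}

\begin{proof}
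Each clause of $\phi$ gives a constant number of clauses and variables, and only the shares are used by more than one clause of $\phi$. This proves the first statement.

Given an assignment to $\psi(\phi)$, assign to each variable of $\phi$ the sum of its shares modulo~$2$. For a clause $C$, the vector of its literal values is $z=\sum_i z_{0,i}$. If all constraints of $C$ hold, then summing (a) over the rows gives $r_5\cdots r_1z=1$. So $z\ne0$, and $C$ is satisfied. Hence each falsified clause of $\phi$ yields its own falsified clause of $\psi(\phi)$.
\end{proof}

\emph{Attach} each variable of $\psi(\phi)$ to one constraint in whose clauses it occurs. For a variable $x$ of $\phi$, let $V_x$ be the set of variables attached to constraints of the clauses that contain $x$. Note that $|V_x|=O(d)$.

\begin{definition}
A set $U$ of variables of $\psi(\phi)$ is \emph{scattered} if $|U\cap V_x|\le4$ for every variable $x$ of $\phi$.
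\end{definition}

\begin{lemma}\label{lem:sim}
Given $\phi$ and a scattered set $U$, one can compute in time $2^{O(|U|)}|\phi|^{O(1)}$ a distribution $\pi_U$ on $\{0,1\}^U$ whose nonzero probabilities are at least $2^{-O(|U|)}$, such that the following holds. If $\phi$ is satisfiable, then there is a random satisfying assignment $\sigma$ of $\psi(\phi)$ whose restriction to every scattered set $U$ has distribution $\pi_U$.
\end{lemma}

\begin{proof}
Suppose first that $\phi$ is satisfiable, and fix a satisfying assignment. We define $\sigma$ by the following independent choices. The shares of each variable are uniform subject to their sum being its value. For a clause with vector of literal values $z\ne0$, the tuple $(r_1,\dots,r_5)$ is uniform in $(\F_8^*)^5$ subject to $r_1\cdots r_5z=1$. Each vector $e_j=(e_{j,i})_{i\in[5]}$ is uniform subject to~(b). The values $z_{j,i}$ are then given by~(a), and (c) holds. Together with the auxiliary variables, this is a satisfying assignment.

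Let $U$ be scattered. Call a constraint \emph{seen} if a variable of $U$ is attached to it. Each clause of $\phi$ has at most four seen constraints. For each clause with at least one, let $h\in[5]$ be the least number that is not the step of any of its seen constraints. Consider the following data:
\begin{enumerate}
\item each share $x_i$ such that some clause containing $x$ has a seen constraint in row~$i$;
\item for each clause with a seen constraint, the values $r_j$ and $e_j$ with $j\ne h$;
\item for each such clause, the vector $z_h=(z_{h,i})_{i\in[5]}$.
\end{enumerate}

These data determine the bits of every seen constraint, and hence the restriction of $\sigma$ to $U$. For type (b) this is clear. A seen constraint of type (a) in row $i$ and step $j<h$ is determined by $z_{0,i}$, which is known from item~1, and by item~2. A constraint of type (a) with step $j>h$, as well as the constraint~(c), is determined by items~2 and~3.

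We now describe the distribution of the data. Since $U$ is scattered, item~1 contains at most four shares of each variable, so it consists of independent uniform bits. In item~2, the four values $r_j$ of a clause are uniform in $\F_8^*$ and the vectors $e_j$ are uniform subject to~(b). They are independent of each other and of all shares. Finally, condition on all shares and on item~2. This fixes $r_h$ and $z_{h-1}$, while $e_h$ remains uniform subject to~(b). Therefore, independently for each clause, $z_h$ is uniform among the vectors whose coordinates sum to
\[
r_1\cdots r_h\,z=(r_{h+1}\cdots r_5)^{-1},
\]
where the empty product is $1$.

With the right-hand side as the prescribed sum, this description does not refer to the satisfying assignment. We use it to define $\pi_U$ for every $\phi$, satisfiable or not. At most $|U|$ clauses have a seen constraint, so the data are uniform on a set of size $2^{O(|U|)}$. Enumerating this set computes $\pi_U$, and its size gives the bound on the nonzero probabilities.
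\end{proof}

We also need that scattered sets are not too rare.

\begin{lemma}\label{lem:scattered}
There are constants $c_1,p_1,\ell_1>0$, depending only on $d$, with the following property. Let $\psi(\phi)$ have $n$ variables, let $\ell_1\le\ell\le p_1n$, and let $S$ and $S'$ be independent uniformly random sets of $\ell$ variables. Then
\[
\Pr[\,S\ne S'\text{ and }S\cup S'\text{ is scattered}\,]\ \ge\ \tfrac12\exp(-c_1\ell^5/n^4).
\]
\end{lemma}

\begin{proof}
Let $c_0$ be a constant that bounds all $|V_x|$. Form two sets $W$ and $W'$ by putting each variable in each of them independently with probability $2\ell/n$. For each $x$, we have $|(W\cup W')\cap V_x|\ge5$ with probability at most $(4c_0\ell/n)^5$, which is at most $1/2$ if $p_1$ is small. The complementary events are decreasing, and there are at most $n$ of them. By Harris's inequality~\cite{Harris}, decreasing events in a product space are positively correlated. So $W\cup W'$ is scattered with probability at least
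\[
\big(1-(4c_0\ell/n)^5\big)^n\ \ge\ \exp(-c_1\ell^5/n^4),\qquad\text{where } c_1=2(4c_0)^5 .
\]

By the Chernoff bound, each of $W$ and $W'$ has fewer than $\ell$ elements with probability at most $\exp(-\ell/4)$. Conditioned on both having at least $\ell$ elements, random $\ell$-subsets of $W$ and $W'$ are distributed as $S$ and $S'$. Subsets of scattered sets are scattered, and $\Pr[S=S']\le 2^{-\ell}$. The probability in the statement is therefore at least $\exp(-c_1\ell^5/n^4)-3\exp(-\ell/4)$. It remains to choose $p_1$ with $c_1p_1^4\le1/8$ and $\ell_1$ with $\exp(\ell_1/8)\ge6$.
\end{proof}

\subsection{Inapproximability within almost polynomial factors}

Let $\psi$ be a $3$-CNF formula with $n$ variables. The graph $G_{\psi,\ell}$ has a vertex for each assignment to a set of exactly $\ell$ variables, called its \emph{domain}. Two distinct vertices are adjacent if they agree on their common variables and together satisfy every clause whose variables all lie in the union of their domains. Manurangsi proved that this graph has no dense subgraph of a certain size when $\psi$ is far from satisfiable.

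\begin{theorem}[\cite{Man}]\label{thm:man}
For all $d',\varepsilon'>0$ there is $\delta>0$ with the following property. Let $\psi$ be a $d'$-bounded $3$-CNF formula with $n$ variables and $\val(\psi)\le1-\varepsilon'$, let $n^{3/4}/\delta\le\ell\le n/2$, and let $m=\binom n\ell$. Then every set of $m$ vertices of $G_{\psi,\ell}$ spans at most $2^{-\delta\ell^4/n^3}\binom m2$ edges.
\end{theorem}

The exponent $\ell^4/n^3$ gained here dominates the exponent $\ell^5/n^4$ lost in Lemma~\ref{lem:scattered}. This is the reason for using five shares.

Fix constants $d$ and $\varepsilon>0$. Let $\phi$ be $d$-bounded, and let $\psi=\psi(\phi)$ have $n$ variables. Let $\delta$ be the constant of Theorem~\ref{thm:man} for the values $d'$ and $\varepsilon'$ given by Lemma~\ref{lem:gap}. Fix $p_0>0$ with $p_0\le\min\{p_1,1/2\}$ and $c_1p_0\le(\delta\ln 2)/8$. We assume that $n$ is sufficiently large and that $n^{4/5}\le\ell\le p_0n$, and we set
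\[
m=\binom n\ell,\qquad g=2^{\delta\ell^4/n^3}.
\]
Then $g\ge 2^{\delta n^{1/5}}$, and the probability in Lemma~\ref{lem:scattered} is at least $g^{-1/8}/2$.

Consider an ordered pair $(x,y)$ of adjacent vertices of $G_{\psi,\ell}$ such that the union $U$ of their domains is scattered. Its \emph{mass} is the probability that $\pi_U$ gives to the common extension of $x$ and $y$. All other ordered pairs have mass $0$.

\begin{definition}
The bipartite graph $F=F_{\phi,\ell}$ is constructed as follows:
\begin{enumerate}
\item[(i)] the sides $L$ and $R$ are disjoint copies of $V(G_{\psi,\ell})$;
\item[(ii)] choose $\kappa\in\{1,1/2,1/4,\dots\}$ so as to maximize the total mass of the pairs whose mass lies in $(\kappa/2,\kappa]$;
\item[(iii)] the edges are the pairs $(x,y)\in L\times R$ with mass in $(\kappa/2,\kappa]$.
\end{enumerate}
\end{definition}

The graph $F$ has $2^{\ell+1}m$ vertices, and by Lemma~\ref{lem:sim} it can be constructed in time $2^{O(\ell\log(n/\ell))}$. We use the capacity $m^2$. The construction may leave $F$ without edges, but the next lemma shows that $\phi$ is then unsatisfiable.

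\begin{lemma}\label{lem:yes}
If $\phi$ is satisfiable, then $F$ has an edge and $\prt(F,m^2)\le g^{1/4}|E(F)|/m$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the random assignment of Lemma~\ref{lem:sim}. Let $S\ne S'$ be two sets of $\ell$ variables with scattered union. The restrictions of $\sigma$ to $S$ and $S'$ are always adjacent in $G_{\psi,\ell}$, so the pairs with domains $S$ and $S'$ have total mass $1$. By Lemma~\ref{lem:scattered}, the total mass of all pairs is at least $g^{-1/8}m^2/2$. Nonzero masses are at least $2^{-O(\ell)}$, so they fall into $O(n)$ of the intervals $(\kappa/2,\kappa]$. The choice of $\kappa$ gives
\begin{equation}\label{eq:mass}
\kappa\,|E(F)|\ =\ \Omega\big(g^{-1/8}m^2/n\big).
\end{equation}
In particular, $F$ has an edge.

Say that an assignment to $\psi$ \emph{covers} an edge of $F$ if it extends both endpoints. The edges covered by one assignment lie between $m$ vertices of $L$ and $m$ vertices of $R$. Thus there are at most $m^2$ of them, and they cost at most $2m$.

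The assignment $\sigma$ covers each edge with probability equal to its mass, which exceeds $\kappa/2$. Draw $\lceil(2/\kappa)\ln(2|E(F)|)\rceil=O(n/\kappa)$ independent samples of $\sigma$. The expected number of edges covered by none of them is at most $1/2$, so some outcome covers all edges. Assign each edge to the first sample that covers it. By~\eqref{eq:mass}, this is an $m^2$-edge partition of cost
\[
O(nm/\kappa)\ =\ O\big(n^2g^{1/8}|E(F)|/m\big).
\]
The lemma follows because $n^2=o(g^{1/8})$.
\end{proof}

\begin{lemma}\label{lem:no}
If $\val(\phi)\le1-\varepsilon$ and $F$ has an edge, then $\ride(F,m^2)\ge g^{1/2}|E(F)|/(3m)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:man} and averaging over subsets of size $m$, any $t\ge m$ vertices of $G_{\psi,\ell}$ span at most $\binom t2/g$ edges. Each edge of $G_{\psi,\ell}$ gives at most two edges of $F$. Hence a set of $t$ vertices of $F$ spans at most $\max\{t,m\}^2/g$ edges, and trivially at most $t^2$ edges.

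We claim that if $t\le m\sqrt g$, then such a set spans at most $tm/\sqrt g$ edges. For $t\le m$, this is the geometric mean of the bounds $m^2/g$ and $t^2$. For $m\le t\le m\sqrt g$, it follows from the bound $t^2/g$.

Now apply Lemma~\ref{lem:windows} with $T=\lfloor m\sqrt g\rfloor\ge m\sqrt g/2$. By the claim,
\[
|E(F)|\ \le\ \frac{m}{\sqrt g}\sum_j|X_j|+\frac{m^2\ride(F,m^2)}{T}\ \le\ \frac{3m}{\sqrt g}\,\ride(F,m^2). \qedhere
\]
\end{proof}

We use the two hypotheses in the following forms. By the sparsification lemma~\cite{IPZ}, ETH implies that satisfiability of $3$-CNF formulas with $m_0$ clauses cannot be decided in time $2^{o(m_0)}$. Gap-ETH~\cite{DinurGap,MR} states that there are $\varepsilon,\rho>0$ such that no algorithm with running time $O(2^{\rho m_0})$ distinguishes satisfiable $3$-CNF formulas with $m_0$ clauses from those of value at most $1-\varepsilon$. By the linear-size degree reduction of~\cite{PY}, these formulas may be assumed to be $d$-bounded for a constant $d$. To obtain a gap from ETH, we use the PCP theorem with nearly linear size, followed by the same degree reduction.

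\begin{theorem}[\cite{DinurPCP}]\label{thm:pcp}
There are constants $a,d,\varepsilon>0$ and a polynomial-time algorithm that maps a $3$-CNF formula with $m_0$ clauses to a $d$-bounded $3$-CNF formula $\phi$ with $O(m_0\log^a m_0)$ clauses. If the input is satisfiable, then so is $\phi$. Otherwise, $\val(\phi)\le1-\varepsilon$.
\end{theorem}

\begin{theorem}\label{thm:eth}
The following statements hold for \textsc{Dial-a-Ride}, even on uniform metrics, and for \textsc{Edge Partition}, even on bipartite graphs:
\begin{enumerate}
\item there is a constant $c$ such that no polynomial-time algorithm has approximation ratio $N^{1/(\log\log N)^c}$, unless ETH fails;
\item no polynomial-time algorithm has approximation ratio $N^{o(1)}$, unless Gap-ETH fails.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that one of the problems has a polynomial-time $\alpha(N)$-approximation. Given a $d$-bounded formula $\phi$, construct $F=F_{\phi,\ell}$. Reject if $F$ has no edge, and otherwise run the algorithm on $(F,m^2)$. By~\eqref{eq:sandwich} and Lemmas~\ref{lem:yes} and~\ref{lem:no}, the quantity $A(F,m^2)\cdot m/|E(F)|$ is at most $2\alpha(N) g^{1/4}$ if $\phi$ is satisfiable, and at least $g^{1/2}/3$ if $\val(\phi)\le1-\varepsilon$. So we distinguish the two cases whenever $\alpha(N)<g^{1/4}/6$.

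Write $p=\ell/n$. The whole procedure takes time $2^{O(np\log(1/p))}$, and $\ell\le\log N=O(\ell\log(1/p))$. Since $\log g=\delta p^3\ell$, there is a constant $c_2>0$ such that the procedure is correct for large $n$ whenever
\begin{equation}\label{eq:ratio}
\alpha(N)\ \le\ N^{c_2p^3/\log(1/p)} .
\end{equation}

\emph{(1.)} Apply Theorem~\ref{thm:pcp} to a formula with $m_0$ clauses. By taking disjoint copies of $\phi$ if necessary, we may assume that $m_0\le n=O(m_0\log^am_0)$. Choose $\ell=\lceil n/\log^{a+1}n\rceil$. Then $np\log(1/p)=o(m_0)$, so the procedure takes time $2^{o(m_0)}$. The exponent in~\eqref{eq:ratio} is $\Omega\big(1/(\log^{3a+3}n\cdot\log\log n)\big)$, and $\log\log N\ge\log\ell\ge\frac45\log n$. Hence, with $c=3a+4$, the ratio $N^{1/(\log\log N)^c}$ satisfies~\eqref{eq:ratio} for large $n$. This contradicts ETH.

\emph{(2.)} Let $\phi$ be a $d$-bounded formula with $m_0$ clauses as in Gap-ETH, so that $n=\Theta(m_0)$. Choose $\ell=\lfloor p'n\rfloor$, where $p'\le p_0$ is a positive constant so small that the procedure takes time $O(2^{\rho m_0})$. The exponent in~\eqref{eq:ratio} is then bounded below by a positive constant, so a ratio $N^{o(1)}$ satisfies~\eqref{eq:ratio} for large $n$. This contradicts Gap-ETH.
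\end{proof}

\section{Conclusions}

We have shown that neither non-preemptive \textsc{Dial-a-Ride} nor \textsc{Edge Partition} has a constant-factor approximation unless $\PP=\NP$, and that under ETH both are hard to approximate within almost polynomial factors. Table~\ref{tab:summary} places these bounds next to the classical approximation ratios. The hard instances of \textsc{Dial-a-Ride} use the metric of a star, so the difficulty already lies in deciding which objects ride together.

We have not proved hardness within $N^{\varepsilon}$ for a fixed $\varepsilon>0$, and this remains open for both problems. It would also be interesting to obtain the almost polynomial bound from a weaker assumption than ETH.

\begin{table}[h]
\centering
\small
\caption{Approximation ratios, and ratios excluded in polynomial time under each assumption.}
\label{tab:summary}
\medskip
\renewcommand{\arraystretch}{1.25}
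\begin{tabular}{|c|c|c c c|}
\hline
 & Achievable & \multicolumn{3}{c|}{Excluded}\\
\hline
 & & $\PP\ne\NP$ & ETH & Gap-ETH\\
\hline\hline
\textsc{Dial-a-Ride} & $O(\sqrt k\log N)$ & $O(1)$ & $N^{1/(\log\log N)^c}$ & $N^{o(1)}$\\
 & \cite{CR,FRT} & [Th.~\ref{thm:np}] & [Th.~\ref{thm:eth}] & [Th.~\ref{thm:eth}]\\
\hline
\textsc{Edge Partition} & $O(\sqrt k)$ & $O(1)$ & $N^{1/(\log\log N)^c}$ & $N^{o(1)}$\\
 & \cite{GHLO} & [Th.~\ref{thm:np}] & [Th.~\ref{thm:eth}] & [Th.~\ref{thm:eth}]\\
\hline
\end{tabular}
\end{table}

\end{document}
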